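# Optimal rates for shape fluctuations in a random growth model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study directed last-passage percolation with geometric weights having arbitrary row and column parameters. We determine, up to absolute constants, the distance between the law of the last-passage time and the Tracy–Widom distribution. This gives a necessary and sufficient condition for Tracy–Widom fluctuations. We also obtain an asymptotic expansion to all orders, and a lower tail estimate, valid for every finite system, with the optimal constant 1/12.

**Keywords.** Last-passage percolation, Schur measure, Tracy–Widom distribution, Berry–Esseen estimate, largest eigenvalue

## 1. Introduction and results

Johansson [Jo1] proved that the last-passage time for i.i.d. geometric weights in a $[\gamma N]\times N$ rectangle has Tracy–Widom fluctuations, when $\gamma$ and the parameter $q$ of the weights are fixed. Dauvergne, Nica and Virág [DNV] showed that for an $M\times N$ rectangle and varying $q$ the limit holds precisely when $M$, $N$ and $qMN$ tend to infinity. Neither result gives a rate. If the parameters depend on the row and the column, other limits also occur, see [BBP], [BP], [Jo2]. In this paper we find the exact order of the error in the Tracy–Widom approximation for every choice of the parameters.

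Let $a_1,\dots,a_M,b_1,\dots,b_N$ be positive numbers with $a_ib_j<1$, and let $w(i,j)$ be independent with
$$\mathbb P[w(i,j)=k]=(1-a_ib_j)(a_ib_j)^k,\qquad k\ge0 .$$
Let $G$ be the maximum of $\sum_{(i,j)\in\pi}w(i,j)$ over all up/right paths $\pi$ from $(1,1)$ to $(M,N)$. The model is unchanged if $(a,b)$ is replaced by $(\zeta a,b/\zeta)$. By monotonicity there is exactly one $\zeta$ after which all parameters are $<1$ and
$$\sum_i\frac{a_i}{(1-a_i)^2}=\sum_j\frac{b_j}{(1-b_j)^2}.\tag{1.1}$$
We use this normalization. Put $K=M+N$, $(q_1,\dots,q_K)=(a_1,\dots,a_M,b_1,\dots,b_N)$, and let $e_k=1$ for $k\le M$, $e_k=-1$ for $k>M$. Define
$$\mu=\sum_k\frac{q_k}{1-q_k},\qquad \sigma^3=\frac12\sum_k\frac{q_k(1+q_k)}{(1-q_k)^3},\qquad L=\frac1{8\sigma^5}\sum_k\frac{q_k(1+q_k)^3}{(1-q_k)^5},$$
and $s_n=(n-\mu)/\sigma$. Let $F$ be the GUE Tracy–Widom distribution function.

**Theorem 1.1.** *There are absolute constants $c,C>0$ such that, for all $M,N,a,b$ with $\sigma\ge1$,*
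$$cL\le\inf_{\beta>0,\,\gamma\in\mathbb R}\ \sup_{n\in\mathbb Z}\big|\mathbb P[G\le n]-F(\beta s_n+\gamma)\big|\le\sum_{n\in\mathbb Z}\big|\mathbb P[G=n]-F(s_n)+F(s_{n-1})\big|\le CL .$$

Thus $L$ plays the role of the Lyapunov ratio in the Berry–Esseen theorem, and no other centering or scaling improves the order of the error. The condition $\sigma\ge1$ only removes a degenerate range. If $\sigma$ is bounded, then $\sum q_k$ is bounded and $\max q_k$ is bounded away from 1, so that
$$\mathbb P[G=0]=\prod_{i,j}(1-a_ib_j)\quad\text{is bounded away from }0.\tag{1.2}$$

To state the expansion we need some more notation. Set
$$v_k=\frac{q_k}{(1-q_k)^2},\quad \alpha_k=\frac{1+q_k}{1-q_k},\quad h=\frac1{2\sigma},\quad x_k=e_kh\alpha_k,\quad\delta=\max_k|x_k| .$$
Since $\alpha_k^2=1+4v_k$ and $\sum v_k\alpha_k=2\sigma^3$, the measure $\nu$ which puts mass $|x_k|(x_k^2-h^2)$ at each $x_k$ is a probability measure. Let $m_j=\int x^jd\nu$. Then $m_2=L$. Looking at the largest atom we see that, for $\sigma\ge1$,
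$$h^2\le L\le\delta^2,\qquad \delta<1.1,\qquad\delta^5\le3L.\tag{1.3}$$
We give $h$ weight 1 and $m_j$ weight $j$.

**Theorem 1.2.** *There are functions $E_j(s)$, $j\ge1$, with the following properties. Each $E_j$ is a finite linear combination of the functions $s^iF^{(d)}(s)$, $i\ge0$, $d\ge1$. Its coefficients are universal rational polynomials in $h^2,m_1,m_2,\dots$, homogeneous of weight $2j$. If $F_r=F+E_1+\dots+E_r$, $r\ge0$, and $\sigma\ge1$, then*
$$\sum_{n\in\mathbb Z}e^{c|s_n|}\big|\mathbb P[G=n]-F_r(s_n)+F_r(s_{n-1})\big|\le C_r\,m_{2r+2},\tag{1.4}$$
*where $c>0$ is absolute and $C_r$ depends only on $r$. The first term is*
$$E_1=As^2F'-BF'',\qquad A=\frac{m_1^2}4-\frac{m_2}5+\frac{2h^2}{15},\quad B=\frac{m_2+h^2}5-\frac{m_1^2}8.\tag{1.5}$$

The theorem will be proved in section 4. The case $r=0$ contains the upper bound in theorem 1.1, and the lower bound will be proved in section 5. By the midpoint rule, (1.4) also gives
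$$\mathbb E[G]=\mu+\tfrac12+\sigma\big(\mathbb E[\chi]+O(L)\big),\qquad \operatorname{Var}G=\sigma^2\big(\operatorname{Var}\chi+O(L)\big),$$
where $\chi$ has distribution $F$.

The proof needs a lower tail estimate that is uniform in the parameters. Let $\theta_k=-e_k\log q_k$. For $\varphi\in\mathbb R$ and $0\le Q<1$ put
$$u_k=\frac{\theta_k-\varphi}2,\quad d_k=\sqrt{\sinh^2u_k+Q},\quad \Psi(\varphi,Q)=\sum_k\big[\log(\cosh u_k+d_k)-e_ku_k\big],$$
$$H(y)=\max_{0\le Q<1}\ \min_\varphi\ \big[\Psi(\varphi,Q)+y\log(1-Q)\big],\qquad 0<y\le\mu .$$

**Theorem 1.3.** *For all $M,N,a,b$ and all integers $0\le n\le\mu$,*
$$\mathbb P[G\le n]\le\exp\Big(-\int_n^\mu H(y)\,dy\Big).\tag{1.6}$$
*In particular, for all $s\ge0$,*
$$\mathbb P[G\le\mu-s\sigma]\le\exp\Big(-\frac{s^3}{12(1+4\delta^2s)}\Big).\tag{1.7}$$

This will be proved in section 3. Since $\log F(-s)\sim-s^3/12$, the constant 12 cannot be decreased. We do not prove a matching lower bound for the probability in (1.6). The need for a finite $N$ estimate of this tail was pointed out in [Jo1], remark 2.5. For i.i.d. weights, sharp estimates for fixed $q$ and $\gamma$ are given in [BDMMZ] and [BCMS], an estimate uniform as $q\to1$ with exponent $3/2$ in [CH], and the exponential case in [BBBK].

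**Corollary 1.4.** *For any sequence of models, $G$ can be centered and scaled so that it converges in distribution to $F$ if and only if*
$$\sigma\,(1-\max_kq_k)\to\infty .$$

*Proof.* The condition says that $\delta\to0$. It implies $\sigma\to\infty$ and $L\to0$, so theorem 1.1 gives the convergence. Conversely, convergence to a continuous law forces $\sigma\to\infty$ by (1.2). Then $L\to0$ by theorem 1.1, and $\delta\to0$ by (1.3). ∎

**Corollary 1.5.** *Let $a_ib_j\equiv q$, $M\ge N$ and $qMN\ge1$. Then*
$$\mu=\frac{q(M+N)+2\sqrt{qMN}}{1-q},\qquad\sigma=\frac{q^{1/6}(\sqrt M+\sqrt{qN})^{2/3}(\sqrt N+\sqrt{qM})^{2/3}}{(1-q)(MN)^{1/6}},$$
*and both distances in theorem 1.1 lie between two absolute multiples of*
$$N^{-2/3}+(qMN)^{-1/3}.$$

*Proof.* Solving (1.1), we find that both sides equal $V=\sqrt q(\sqrt M+\sqrt{qN})(\sqrt N+\sqrt{qM})/(1-q)^2$, and that the $\alpha_k$ take the two values
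$$\alpha=\frac{1+q+2\sqrt{qN/M}}{1-q}\le\alpha'=\frac{1+q+2\sqrt{qM/N}}{1-q}.$$
This gives $\mu$ and $\sigma^3=V(\alpha+\alpha')/2\ge\sqrt{qMN}\ge1$. Finally $L=h^2(\alpha^3+\alpha'^3)/(\alpha+\alpha')$, so $L^{3/2}\asymp\alpha'^2/V\asymp N^{-1}+(qMN)^{-1/2}$. ∎

For fixed $q$ and $M=[\gamma N]$ this is theorem 1.2 of [Jo1], now in total variation and with the exact rate $N^{-2/3}$.

Next, let $G'$ be the last-passage time for independent exponential weights with rates $\pi_i+\pi'_j>0$. Shift the parameters so that they are positive and $\sum\pi_i^{-2}=\sum\pi_j'^{-2}$. Put $Z_l=\sum\pi_i^{-l}+\sum\pi_j'^{-l}$.

**Corollary 1.6.** *The total variation distance between the law of $(G'-Z_1)/Z_3^{1/3}$ and $F$ is at most $CZ_5/Z_3^{5/3}$. For every centering and scaling of $G'$, the Kolmogorov distance to $F$ is at least $cZ_5/Z_3^{5/3}$.*

*Proof.* Take $a_i=e^{-\epsilon\pi_i}$, $b_j=e^{-\epsilon\pi'_j}$ and let $\epsilon\to0$. Then $\epsilon G\to G'$ in distribution, $\epsilon\mu\to Z_1$, $\epsilon^3\sigma^3\to Z_3$ and $L\to Z_5/Z_3^{5/3}$. Total variation distance is lower semicontinuous under weak convergence. The distribution functions converge uniformly, since the law of $G'$ is continuous. Hence both bounds in theorem 1.1 pass to the limit. ∎

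If the $\pi_j'$ are equal, $G'$ is distributed as the largest eigenvalue of a complex Wishart matrix with an arbitrary covariance, [BBP]. For such matrices the Tracy–Widom limit was proved in [EK2] under regularity assumptions on the covariance.

**Remark 1.7.** The rate $N^{-2/3}$ was known for white Wishart matrices, [EK1], and there are corresponding results for Poissonian last passage and the exclusion process, [BJ], [FF]. Expansions for these and other unitary ensembles are given in [Bo1], [Bo2], [LMZ]. The form of the $E_j$, as combinations of derivatives of $F$, was discovered by Bornemann, who checked it by computer algebra up to order ten, see also [AB]. Here it follows in all orders from Virasoro identities of the kind used in [ASM]. In the Gaussian and Poissonian limits, (1.5) reduces to the terms found in [Bo2] and [BJ].

**Remark 1.8.** We do not consider general weight distributions, conjecture 1.9 in [Jo1]. A proof of universality, under assumptions on the weights, has been announced in the preprint [BYZ]. It is not used here.

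## 2. The Fredholm determinant

### 2.1 A contour integral series

By the Knuth correspondence, $G$ is the first row of a Schur measure, [BR], [Ok]:
$$\mathbb P[G\le n]=\prod_{i,j}(1-a_ib_j)\sum_{\lambda_1\le n}s_\lambda(a)s_\lambda(b).\tag{2.1}$$
Let $\Phi(z)=\prod_j(1-b_j/z)/\prod_i(1-a_iz)$ and $\Phi^*(z)=1/\Phi(1/z)$, with Laurent coefficients $\Phi_l,\Phi^*_l$ on the unit circle. The Borodin–Okounkov formula, [BO], states that for $n\ge0$
$$\mathbb P[G\le n]=\det(I-\mathcal H\mathcal H^*),\qquad\mathcal H=(\Phi_{n+i+j+1})_{i,j\ge0},\quad\mathcal H^*=(\Phi^*_{n+i+j+1})_{i,j\ge0}.$$
We have $\mathcal H=\frac1{2\pi i}\oint\Phi(z)z^{-n}\,\mathbf e_z\otimes\mathbf e_z\,dz$, where $\mathbf e_z=(z^{-i-1})_{i\ge0}$ and $|z|$ is slightly larger than 1. Also $\mathbf e_z\cdot\mathbf e_w=1/(zw-1)$. Taking traces of exterior powers gives
$$\mathbb P[G\le n]=\sum_{k\ge0}\frac{(-1)^k}{k!^2}\oint\!\cdots\!\oint\det\Big(\frac1{z_iw_j-1}\Big)^2\prod_{i=1}^k\frac{\Phi(z_i)\Phi^*(w_i)}{(z_iw_i)^n}\frac{dz_i\,dw_i}{(2\pi i)^2}.$$

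Substitute $z=(1+h\xi)/(1-h\xi)$ and $w=(1+h\eta)/(1-h\eta)$. The squared determinant times the differentials becomes $\det(1/(\xi_i+\eta_j))^2d^k\xi\, d^k\eta$. By (1.1), that is $\sum e_kv_k=0$,
$$\frac{z\Phi'(z)}{\Phi(z)}-\mu=2h\xi\sum_k\frac{e_kv_k}{1-x_k\xi}=\sigma\xi^2\int\frac{d\nu(x)}{1-x\xi}.$$
Hence $\Phi(z)z^{-n}/\Phi(1)=e^{W_{s_n}(\xi)}$, where $W_s=f-s\psi$, $f(0)=\psi(0)=0$ and
$$f'(\xi)=\frac{\xi^2}{1-h^2\xi^2}\int\frac{d\nu(x)}{1-x\xi},\qquad\psi'(\xi)=\frac1{1-h^2\xi^2}.\tag{2.2}$$
These functions are analytic in the plane slit along the real set $|\xi|\ge1/\delta$. The corresponding function for $\Phi^*$ is $-W_s(-\eta)$. It is given by (2.2) with $\nu$ reflected, so it satisfies all the estimates that we prove for $W_s$.

For a contour $\Gamma$ in the right half plane and a function $P$ of the integration variables, write
$$\langle P\rangle_{W,\Gamma}=\sum_{k\ge0}\frac{(-1)^k}{k!^2}\int_{\Gamma^{2k}}P\,\det\Big(\frac1{\xi_i+\eta_j}\Big)^2\prod_{i=1}^ke^{W(\xi_i)-W(-\eta_i)}\frac{d\xi_i\,d\eta_i}{(2\pi i)^2}.\tag{2.3}$$
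Recall from [TW] that $F(s)=\det(I-\mathcal A_s^2)$, where $\mathcal A_s$ has kernel $\operatorname{Ai}(s+x+y)$ on $L^2(0,\infty)$. The same computation, with $\mathbf e_\xi(x)=e^{-\xi x}$, gives
$$F(s)=\langle1\rangle_{W^0_s,\Gamma},\qquad W^0_s(\xi)=\xi^3/3-s\xi,$$
for any upward contour $\Gamma$ ending in rays with $\pi/6<|\arg\xi|<\pi/2$. All such series will be estimated by the following lemma.

**Lemma 2.1.** *Let $\lambda,\lambda'$ be positive measures on the right half plane, and let $T=\iint|\xi+\eta|^{-2}d\lambda(\xi)d\lambda'(\eta)$. Then*
$$\frac1{k!^2}\int\Big|\det\Big(\frac1{\xi_i+\eta_j}\Big)\Big|^2d\lambda^k(\xi)\,d\lambda'^k(\eta)\le\frac{T^k}{k!}.$$

*Proof.* The $\eta$-integral is $k!$ times the Gram determinant of the functions $(\xi_i+\cdot)^{-1}$ in $L^2(\lambda')$. A Gram determinant is at most the product of its diagonal entries. ∎

### 2.2 The contour

One contour will serve for all values of the parameters. Let $\Lambda$ be the lobe of the lemniscate $|1-h^2\xi^2|=1$ in the right half plane,
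$$\Lambda=\{te^{i\vartheta}\,;\ h^2t^2=2\cos2\vartheta,\ |\vartheta|\le\pi/4\}.$$
For $h=0$ it is the pair of rays $\vartheta=\pm\pi/4$. By scaling, the part of $\Lambda$ in $|\xi|\le t$ has length at most $Ct$. Hence $|\psi(\xi)|\le C|\xi|$ on $\Lambda$.

**Lemma 2.2.** *Along each half of $\Lambda$,*
$$\frac d{dt}\operatorname{Re}W_s=-\frac1{2\cos\vartheta}\Big(t^2\int\frac{d\nu(x)}{|1-x\xi|^2}+s\Big),$$
*and the bracket is at least $t^2/(1+\delta t)^2+s$.*

*Proof.* On the upper half, $1-h^2\xi^2=-e^{4i\vartheta}$. Therefore
$$\frac{\xi\,d\xi}{1-h^2\xi^2}=-\frac{2i\,d\vartheta}{h^2}=\frac{it\,dt}{\sin2\vartheta},$$
and the two outer expressions agree also when $h=0$. Insert this in (2.2), and use $\operatorname{Im}[\xi/(1-x\xi)]=t\sin\vartheta/|1-x\xi|^2$ and $\operatorname{Im}[1/\xi]=-\sin\vartheta/t$. The lower half follows by conjugation. ∎

Cut $\Lambda$ open at its right endpoint $\sqrt2/h$. Replace a piece around the origin by an arc in $\{\operatorname{Re}\xi>0,\ |\xi|<1/\delta\}$, and orient this arc upwards. For the resulting contour $\Gamma$ put
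$$D(s)=\langle1\rangle_{W_s,\Gamma}.$$
This is a smooth function of $s\in\mathbb R$ which does not depend on the arc. When $s=s_n$ the integrands are rational, with poles in the right half plane only in $[1/\delta,1/h]$, and $\Gamma$ encircles this interval. Thus
$$D(s_n)=\mathbb P[G\le n],\qquad n\ge0.\tag{2.4}$$

Let $\sigma\ge1$, and let $\Gamma_0$ be obtained by replacing the part of $\Lambda$ in $|\xi|<1/4$ by a vertical chord. On $\Gamma_0$ we have $\operatorname{Re}\xi\ge1/6$, and by lemma 2.2,
$$|e^{W_s(\xi)}|\le Ce^{-c|\xi|-cs},\qquad s\ge0.\tag{2.5}$$
Lemma 2.1 now gives absolute constants $C,c_0>0$ such that
$$\mathbb P[G>n]\le Ce^{-c_0s_n},\qquad s_n\ge0.\tag{2.6}$$

## 3. Proof of the lower tail estimate

We will show that the right hand side of (1.6) is a supersolution of an equation satisfied by the left hand side. In this section the parameters vary. We write
$$(X_1,\dots,X_K)=(1/a_1,\dots,1/a_M,b_1,\dots,b_N),\qquad X_k=e^{\theta_k},\qquad\partial_k=\partial/\partial\theta_k,$$
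without imposing (1.1). The normalization is a translation of $\theta$, which does not change $H$.

### 3.1 The variational problem

We have
$$\partial_\varphi\Psi=-\frac12\sum_k\Big(\frac{\sinh u_k}{d_k}-e_k\Big),\qquad(1-Q)\,\partial_Q\Psi=\frac12\sum_k\Big(\frac{\cosh u_k}{d_k}-1\Big).\tag{3.1}$$
The function $\Psi$ is concave in $Q$. For $Q>0$ it is strictly convex in $\varphi$, with a unique minimum at a point $\varphi(Q)$ which depends smoothly on $(Q,\theta)$.

Suppose that $\varphi$ separates $\{\theta_k\}_{k\le M}$ from $\{\theta_k\}_{k>M}$. Then $Q^{-1}\partial_\varphi\Psi$ extends smoothly to $Q=0$, with value $\sum e_k/(4\sinh^2u_k)$. This has a simple zero where $\zeta=e^\varphi$ gives (1.1). By the implicit function theorem, $\varphi(Q)$ is smooth up to $Q=0$.

Let $y(Q)$ be the second expression in (3.1), evaluated at $\varphi(Q)$. Then $y(0)=\mu$ and $y(1-)=0$. Since $y(Q)/(1-Q)$ is the derivative of the concave function $\min_\varphi\Psi$, we have $y'\le-y/(1-Q)<0$. Hence, for $0<y\le\mu$, the saddle point defining $H(y)$ is a smooth function of $(y,\theta)$. It satisfies
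$$\sum_k\frac{\sinh u_k}{d_k}=M-N,\qquad\sum_k\frac{\cosh u_k}{d_k}=2y+K,\tag{3.2}$$
and by criticality
$$\partial_kH=\frac12\Big(\frac{\sinh u_k}{d_k}-e_k\Big).\tag{3.3}$$
Also $0\le H\le K\log2$.

Fix a real $n>0$. Let $J=\int_n^\mu H\,dy$ if $\mu>n$, and $J=0$ otherwise. Both $H$ and $\partial_kH$ vanish at $y=\mu$. Therefore $J$ is $C^2$ in $\theta$, and vanishes with its first two derivatives where $\mu\le n$.

### 3.2 A supersolution

Put $\ell_k=K-k+n1_{k\le M}$, $\Delta=\prod_{k<l}(X_k-X_l)$ and
$$I=e^{-J}\prod_{k\le M}X_k^n\prod_{k\le M<l}(1-X_l/X_k)^{-1}.$$

**Lemma 3.1.** *In the chamber $\theta_1>\dots>\theta_K$ we have $\sum_k\partial_k^2(\Delta I)\le|\ell|^2\Delta I$.*

*Proof.* The function $e^J\Delta I$ is a linear combination of exponentials $e^{\ell'\cdot\theta}$, where $\ell'$ is a permutation of $\ell$. So there is equality where $\mu\le n$.

Assume that $\mu>n$. Let $(\varphi,Q)$ be the saddle point for $y=n$, and let $\zeta=e^\varphi$. We use the one-cut ansatz familiar from matrix models. For $x\ge0$ set
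$$R(x)=\sqrt{(x-\zeta)^2+4Q\zeta x},\qquad R_k=R(X_k)=2\sqrt{\zeta X_k}\,d_k,$$
$$Y(x)=R(x)\sum_l\frac{X_l}{(x-X_l)R_l},\qquad P(x)=n+N-\sum_l\frac x{x-X_l},\qquad\rho=\frac{P+Y}2 .$$
The function $\rho$ is regular at each $X_k$, and we write $\rho_k=\rho(X_k)$. We have $(X_k-\zeta)/R_k=\sinh u_k/d_k$ and $(X_k+\zeta)/R_k=\cosh u_k/d_k$. Thus (3.2) says that
$$Y(0)=-(n+N),\qquad Y(\infty)=n+M .$$
In particular $\rho(0)=0$ and $\rho(\infty)=n$.

We first compute the derivatives of $Y$ at fixed $x$. If $\partial$ is $\partial_n$ or $\partial_k$, then $R\,\partial Y$ is rational in $x$, with poles only among the $X_l$. Furthermore $Y-X_l/(x-X_l)$ is smooth in all variables near $x=X_l$.

It follows that $R\,\partial_nY$ is a polynomial, and the values at $0$ and $\infty$ give
$$\partial_nY(x)=(x-\zeta)/R(x).\tag{3.4}$$
Similarly, $R\,\partial_kY$ vanishes at $0$, is bounded at $\infty$, and has at most a double pole at $X_k$ and no other pole. So it equals $xX_kT_k(x)/(x-X_k)^2$ with $T_k$ linear. Since $\partial_kY-xX_k/(x-X_k)^2$ is bounded near $X_k$, $T_k$ is the tangent line of $R$ at $X_k$. Now $R(x)$ is the distance from $x$ to a fixed complex number, so $R$ is convex. Therefore
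$$2(\partial_k\rho)(x)=\frac{xX_k}{(x-X_k)^2}\Big(\frac{T_k(x)}{R(x)}-1\Big)\le0.\tag{3.5}$$

Next we claim that
$$\partial_k\log I=\rho_k.\tag{3.6}$$
By (3.3) and (3.4), both sides have $n$-derivative $\frac12(1+\sinh u_k/d_k)$. At $n=\mu$ we have $R(x)=|x-\zeta|$. Partial fractions and $Y(\infty)=n+M$ then give
$$\rho(x)=n-\sum_{l>M}\frac{X_l}{x-X_l}\quad(x>\zeta),\qquad\rho(x)=\sum_{l\le M}\frac x{X_l-x}\quad(x<\zeta).$$
At $x=X_k$ this equals $\partial_k\log I$, which proves the claim.

Finally, $\rho(P-\rho)=(P^2-Y^2)/4$ is rational. It has at most simple poles, at the $X_l$, with residues $-X_l\rho_l$. It vanishes at $0$ and equals $-nM$ at $\infty$. Hence it equals $-\sum_l\rho_lx/(x-X_l)$, and $\sum\rho_l=nM$. In other words,
$$\rho(x)^2+\sum_l\frac{x(\rho(x)-\rho_l)}{x-X_l}=(n+N)\rho(x).$$
Put $x=X_k$ and sum over $k$. This gives
$$\sum_k\Big[\rho_k^2+X_k\rho'(X_k)+2\rho_k\sum_{l\ne k}\frac{X_k}{X_k-X_l}\Big]=nM(n+N+K-1)=|\ell|^2-\sum_{j<K}j^2 .$$
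We have $\sum\partial_k^2\Delta=(\sum_{j<K}j^2)\Delta$ and $\partial_k\rho_k=X_k\rho'(X_k)+(\partial_k\rho)(X_k)$. Using (3.6) we obtain
$$\frac{\sum_k\partial_k^2(\Delta I)}{\Delta I}=|\ell|^2+\sum_k(\partial_k\rho)(X_k),$$
and (3.5) completes the proof. ∎

We can now prove (1.6). Let $\Pi=\prod(1-X_l/X_k)$, where the product is over the pairs $k<l$ with $e_k=e_l$. Put
$$U=e^{-\ell\cdot\theta}\Delta I=e^{-J}\Pi,\qquad U_0=e^{-\ell\cdot\theta}\det(X_k^{\ell_j}).$$
The branching rule for Schur polynomials gives
$$\sum_{\lambda_1\le n}s_\lambda(a)s_\lambda(b)=(a_1\cdots a_M)^n\,s_{(n^M)}(X).$$
By (2.1) and the bialternant formula, $U_0=\mathbb P[G\le n]\,\Pi$ when $n$ is an integer.

Run a Brownian motion with drift $\ell$ from $\theta$, and let $\tau$ be its exit time from the chamber. The function $U_0$ is bounded in the chamber, vanishes on the walls, and is annihilated by the generator $\frac12\nabla^2+\ell\cdot\nabla$. It tends to 1 when all gaps $\theta_k-\theta_{k+1}$ tend to infinity, which happens almost surely. Hence $U_0(\theta)=\mathbb P[\tau=\infty]$, as in [BBO].

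By lemma 3.1, $U\ge0$ is superharmonic for the same generator. It also tends to 1 along the path, because $\mu\to0$. Optional stopping and Fatou's lemma give $U\ge U_0$. Letting $n\downarrow0$, we see that this also holds for $n=0$. This proves (1.6) for distinct parameters, which we may order by the symmetry of (2.1). The general case follows by continuity.

### 3.3 The explicit bound

Assume (1.1) again. Let $y=\mu-t\sigma>0$, with $t>0$, and choose
$$Q=\frac\lambda{\sigma^2},\qquad\lambda=\frac t{2(1+4\delta^2t)}.$$
Then $Q<1$, since $\mu<2\sigma^3$. Also $z_k:=v_kQ\le\delta^2\lambda\le1/8$.

Put $g(u)=\log(\cosh u+\sqrt{\sinh^2u+Q})-u$ and $\omega_k=|\theta_k|/2$. Then $g$ is convex, $\Psi(\varphi,Q)=\sum g(\omega_k-e_k\varphi/2)$, and
$$0\le g'(\omega_k)+2z_k=(1+4z_k)^{-1/2}-1+2z_k\le6z_k^2 .$$
The point $\omega_k'\in(0,\omega_k]$ where $g'=-2z_k$ satisfies
$$\frac{\sinh^2\omega_k}{\sinh^2\omega_k'}=\frac{1-z_k}{(1-2z_k)^2}\le e^{5z_k}.$$
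Since $\coth\ge\alpha_k$ on $[\omega_k',\omega_k]$, we get $\omega_k-\omega_k'\le5z_k/(2\alpha_k)$. Using the tangent lines at $\omega_k'$ and at $\omega_k$, we find that for all real $u$,
$$g(u)\ge g(\omega_k)-2z_k(u-\omega_k)-15z_k^3/\alpha_k .$$
When we sum over $k$, the linear terms cancel by (1.1). Also $z_k^3/\alpha_k\le\frac14\delta^2\lambda\,v_k\alpha_kQ^2$. Hence
$$\min_\varphi\Psi(\varphi,Q)\ge\Psi(0,Q)-8\delta^2\lambda^3/\sigma .$$

At $\varphi=0$ we have $\cosh u_k/d_k=\alpha_k(1+4v_kQ)^{-1/2}\ge\alpha_k(1-2v_kQ)$. So (3.1) and $\lambda\le t/2$ give
$$\Psi(0,Q)+y\log(1-Q)\ge\int_0^Q\frac{\mu-y-2\sigma^3Q'}{1-Q'}\,dQ'\ge\frac{t\lambda-\lambda^2}\sigma .$$
Since $\lambda(1+8\delta^2\lambda)\le t/2$, we conclude that
$$\sigma H(y)\ge\frac{t\lambda}2=\frac{t^2}{4(1+4\delta^2t)}.$$
Integration gives (1.7), and theorem 1.3 is proved.

## 4. Asymptotics for the determinant

By the Painlevé II representation of $F$, [TW], and the asymptotics of its solution, [HM], we have for $d\ge1$
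$$F^{(d)}(-s)=O(e^{-s^3/13}),\quad F^{(d)}(s)=O(e^{-s^{3/2}}),\quad-F''(s)\sim\operatorname{Ai}(s)^2\qquad(s\to\infty).\tag{4.1}$$

### 4.1 The coefficients

Write $\langle\cdot\rangle$ for (2.3) with $W=W_s^0$, and put $p_j=\sum_i\big(\xi_i^j-(-\eta_i)^j\big)$. Then $p_0=0$ and $\langle p_1^d\rangle=(-1)^dF^{(d)}(s)$.

**Lemma 4.1.** *For $l\ge-1$ and any polynomial $P$ in $p_1,p_2,\dots$,*
$$\Big\langle\Big(p_{l+3}-sp_{l+1}+\sum_{j=1}^{l-1}p_jp_{l-j}\Big)P+\sum_{j\ge1}jp_{j+l}\frac{\partial P}{\partial p_j}\Big\rangle=0.\tag{4.2}$$
*Consequently, for every nonconstant monomial $P$, $\langle P\rangle$ is an integer combination of the functions $s^iF^{(d)}(s)$, $d\ge1$.*

*Proof.* Let $y_1,\dots,y_{2k}$ be the points $\xi_i$ and $-\eta_i$, with signs $\varepsilon_i=1$ and $-1$ respectively. By Cauchy's determinant formula, the integrand in (2.3) is
$$\Omega=P\prod_{i<j}(y_i-y_j)^{2\varepsilon_i\varepsilon_j}e^{p_3/3-sp_1}.$$
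The integral of $\sum_i\partial_{y_i}(y_i^{l+1}\Omega)$ vanishes. Since
$$(l+1)\sum_iy_i^l+\sum_{i\ne j}\varepsilon_i\varepsilon_j\frac{y_i^{l+1}-y_j^{l+1}}{y_i-y_j}=\sum_{j=0}^lp_jp_{l-j},$$
this is (4.2).

Give $p_j$ degree $j$. Then (4.2) expresses any monomial with a factor $p_j$, $j\ge2$, in terms of nonconstant monomials of lower degree. By induction only powers of $p_1$ remain. ∎

In particular, (4.2) gives successively
$$\langle p_3\rangle=-sF',\quad\langle p_5\rangle=-s^2F'-F'',\quad\langle p_2p_4\rangle=4sF',\quad\langle p_4^2\rangle=8s^2F'+4F''.\tag{4.3}$$

Let $W^\tau_s$ be defined by (2.2) with $h$ and $x$ replaced by $\tau h$ and $\tau x$. Thus $W_s^1=W_s$, and $\tau=0$ gives the Airy function case. Define polynomials $P_j$ by
$$\prod_ie^{W^\tau_s(\xi_i)-W_s^\tau(-\eta_i)}=e^{p_3/3-sp_1}\sum_{j\ge0}\tau^jP_j .$$
Explicitly,
$$\sum_j\tau^jP_j=\exp\sum_{l\ge1}\tau^l\Big[(m_l+h^2m_{l-2}+h^4m_{l-4}+\cdots)\frac{p_{l+3}}{l+3}-1_{l\text{ even}}\,sh^l\frac{p_{l+1}}{l+1}\Big],$$
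where $m_0=1$ and moments with negative index are omitted.

Interchanging $\xi$ and $\eta$ preserves $\langle\cdot\rangle$ and sends $p_j$ to $(-1)^{j+1}p_j$. It therefore sends $P_j$ to $(-1)^jP_j$, so $\langle P_j\rangle=0$ for odd $j$. We define
$$E_j=\langle P_{2j}\rangle .$$
By lemma 4.1, $E_j$ has the form stated in theorem 1.2. Since
$$P_2=\frac{m_2+h^2}5p_5-\frac{sh^2}3p_3+\frac{m_1^2}{32}p_4^2,$$
(4.3) gives (1.5). On the support of $\nu$ we have $h\le|x|$. By Hölder's inequality,
$$\text{every coefficient of }E_j\text{ is at most }C_jm_{2j}\text{ in absolute value}.\tag{4.4}$$

### 4.2 The remainder

For small $\delta$ put $S=(\log1/\delta)^{1/2}$ and $R=S^4$.

**Lemma 4.2.** *Given $J$, the following holds for every sufficiently large $r$. There are $\delta_0>0$ and $C$, depending only on $J$ and $r$, such that*
$$|D'(s)-F_r'(s)|\le C\delta^J,\qquad-S\le s\le R,\quad\delta\le\delta_0 .$$

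*Proof.* We take $\Gamma$ symmetric about the real axis. Its upper half goes vertically from $1/S$ to $1/S+2i\sqrt S$, then horizontally to the right until it meets $\Lambda$, and then along $\Lambda$. Since $hR\to0$ as $\delta\to0$, it meets $\Lambda$ at a radius $t_0=(1+o(1))\sqrt{8S}$. Let $\Gamma'$ be the part of $\Gamma$ in $|\xi|\le R$, and let $\Gamma''$ be $\Gamma'$ continued radially to infinity.

For $|\xi|\le R$ and $|\tau|\le\delta^{-1/2}$, (2.2) gives
$$|W^\tau_s-W_s^0|\le C\delta^{1/2}R^4\le1,\qquad|\partial_sW^\tau_s|\le C|\xi|.\tag{4.5}$$
If $\xi=x+iy$ with $x>0$, then $\operatorname{Re}W^0_s\le x(x^2/3-y^2+S)$. This is at most 2 on the vertical and horizontal segments, and at most $-c|\xi|^3$ on the rest of $\Gamma''$. On $\Lambda$ beyond $t_0$, lemma 2.2 gives $\frac d{dt}\operatorname{Re}W_s\le-3S$. Hence, for each of the three pairs
$$(W,\text{contour})=(W_s,\Gamma),\quad(W_s^\tau,\Gamma'),\quad(W_s^0,\Gamma''),$$
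we have
$$e^{|\xi|/S}|e^{W(\xi)}|\le Ce^{-(|\xi|-t_0)_+}.$$

Let $\lambda$ be the right hand side times arc length. Its total mass is $O(\sqrt S)$. Since $\operatorname{Re}\xi\ge1/S$ on the contours, $\int|\xi+\eta|^{-2}d\lambda(\eta)=O(S)$ uniformly in $\xi$. Put $\Xi=\sum_i(|\xi_i|+|\eta_i|)$. By lemma 2.1, in all three cases
$$\text{the series }\langle e^{\Xi/S}\rangle,\text{ with absolute values inside the integrals, is at most }e^{CS^{3/2}}.\tag{4.6}$$

Differentiation with respect to $s$ inserts a factor bounded by $C\Xi$, and $|p_j|\le\Xi^j$. If some variable lies outside $\Gamma'$, then $\Xi>R$. By (4.6), replacing $\Gamma$ by $\Gamma'$ in $D'(s)$, or $\Gamma''$ by $\Gamma'$ in $\partial_s\langle P_j\rangle$, causes an error of at most
$$C_jR^{C_j}e^{CS^{3/2}-S^3/2}.$$
Since $\delta=e^{-S^2}$, this is smaller than any power of $\delta$.

By (4.5) and (4.6), the function $\tau\mapsto\partial_s\langle1\rangle_{W^\tau_s,\Gamma'}$ is analytic and bounded by $1/\delta$ in $|\tau|\le\delta^{-1/2}$. Its Taylor coefficients are $\partial_s\langle P_j\rangle_{W_s^0,\Gamma'}$. By Cauchy's estimate, its value at $\tau=1$ differs from the sum of the coefficients with $j\le2r+1$ by $O(\delta^r)$. The lemma follows for $r\ge J$. ∎

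We can now prove (1.4). Take $c=c_0/2$, with $c_0$ as in (2.6), and fix $r$. Put $J=5(r+1)$. By (1.3) and Jensen's inequality, $\delta^J\le C_rm_{2r+2}$.

By (1.7), (2.6), (4.1) and (4.4), the left hand side of (1.4) is always bounded by a constant $C_r$. So we may assume that $\delta$ is smaller than a constant depending on $r$.

Let $S_1=(J/c)\log(1/\delta)\le R$. By the same four estimates, the terms with $s_n>S_1$ contribute $O(e^{-cS_1})$, and the terms with $s_{n-1}<-S$ contribute $O(e^{-c'S^3})$ for some $c'>0$. Both are $O(\delta^J)$.

The remaining terms have $n\ge1$, because $\mu/\sigma=\sum(|x_k|-h)\ge1/(2\delta^2)>S$. By (2.4) they contribute at most
$$C\int_{-S}^{S_1}e^{c|s|}\,|D'(s)-F_r'(s)|\,ds .$$
Apply lemma 4.2 with $2J+1$ in place of $J$, and with some $r'>r$. The part $D'-F_{r'}'$ contributes $O(\delta^J)$. The part $F'_{r'}-F'_r$ contributes $O(m_{2r+2})$, by (4.1), (4.4) and $\delta\le1$. This proves theorem 1.2.

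## 5. Proof of the lower bound

Suppose that the first inequality in theorem 1.1 is false. Then there is a sequence of models with $\sigma\ge1$, and numbers $\beta>0$, $\gamma$, such that
$$\sup_n|\mathbb P[G\le n]-F(\beta s_n+\gamma)|=o(L).\tag{5.1}$$
By (1.3), $L$ is bounded. After passing to a subsequence we are in one of the following three cases.

### 5.1 Bounded $\sigma$

Here $\max q_k$ is bounded away from 1. By (1.1), $\sum a_i$ and $\sum b_j$ are bounded above and below. By (1.2) and (2.1), both $\mathbb P[G=0]$ and
$$\mathbb P[G=2]\ge\mathbb P[G=0]\,s_{(2)}(a)s_{(2)}(b)$$
are bounded below. So (5.1) shows that $\beta s_0+\gamma$ and $\beta s_1+\gamma$ are bounded. Then $\beta s_{-1}+\gamma$ is bounded too. This contradicts (5.1), since $\mathbb P[G\le-1]=0$ and $F>0$.

### 5.2 The case $L\to0$

Now $\sigma\to\infty$ and $m_4\le\delta^2L=o(L)$. By theorem 1.2 with $r=1$,
$$F(s_n)+As_n^2F'(s_n)-BF''(s_n)-F(\beta s_n+\gamma)=o(L)$$
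uniformly in $n$. We have $A,B=O(L)$, and $B\ge3L/40$ since $m_1^2\le m_2$.

Taking $s_n$ near 0 and near 1, we see that $\beta-1$ and $\gamma$ are $O(L)$. Divide by $L$ and pass to a subsequence. Since the points $s_n$ become dense, we get
$$(A's^2-\beta's-\gamma')F'(s)=B'F''(s),\qquad s\in\mathbb R,$$
with $B'>0$. Then $\log F'$ is a polynomial. This is impossible, since $\log F'(s)\sim-\frac43s^{3/2}$ as $s\to\infty$.

### 5.3 The case $\sigma\to\infty$ with $L$ bounded below

We may assume that $\nu$ converges weakly to a measure $\nu_\infty$, which is not concentrated at 0. For each $\epsilon>0$ the number of $k$ with $|x_k|\ge\epsilon$ stays bounded. Hence, away from 0, $\nu_\infty$ consists of isolated atoms $x$ of mass $\kappa|x|^3$, where the multiplicity $\kappa$ is a positive integer.

From now on $f$ is defined by (2.2) with $h=0$ and $\nu=\nu_\infty$, and $g(\eta)=-f(-\eta)$. In the right half plane, $e^f$ is meromorphic, with a pole of order $\kappa$ at $1/x$ for each positive atom $x$. The same holds for $e^g$ and the negative atoms.

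By (2.5), lemma 2.1 and dominated convergence, $D(s)$ converges locally uniformly on $s\ge0$ to $D_\infty(s)=\langle1\rangle_{f-s\xi,\Gamma_0}$. The limit takes values in $[0,1]$ and tends to 1 as $s\to\infty$. Put
$$\mathcal A(s)=\frac1{2\pi i}\int_{\Gamma_0}e^{f(\xi)-s\xi}d\xi,\qquad\mathcal B(s)=\frac1{2\pi i}\int_{\Gamma_0}e^{g(\eta)-s\eta}d\eta .$$
Differentiate the series twice. The term $k=1$ gives $-\mathcal A\mathcal B$, and lemma 2.1 bounds the others:
$$-D_\infty''=\mathcal A\mathcal B+O\big((\mathcal A^*\mathcal B^*)^2\big),\qquad s\to\infty.\tag{5.2}$$
Here $\mathcal A^*=\int(1+|\xi|)^2|e^{f-s\xi}||d\xi|$, taken along $\Gamma_0$ or any deformation of it in $\operatorname{Re}\xi\ge1/6$, and $\mathcal B^*$ is defined similarly.

By symmetry we may assume that there is a positive atom. Let $x_+$ be the largest one and $\kappa$ its multiplicity. Moving the chord of $\Gamma_0$ just beyond $1/x_+$, or just before it, gives
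$$\mathcal A(s)\sim Cs^{\kappa-1}e^{-s/x_+},\quad C\ne0,\qquad\mathcal A^*(s)=O(e^{-(1/x_+-\epsilon)s})\tag{5.3}$$
for every small $\epsilon>0$.

**Lemma 5.1.** *As $s\to\infty$, $\mathcal B(s)\ne0$ and $-D_\infty''(s)\sim\mathcal A(s)\mathcal B(s)$. If $\nu_\infty$ has no negative atom, then $g'''$ is positive and nonincreasing on $(0,\infty)$, and*
$$e^{g(t)}=\int_{\mathbb R}\mathcal B(s)e^{st}ds,\qquad t>0,\tag{5.4}$$
*where the integral converges absolutely and $\mathcal B$ is defined on $\mathbb R$ by integration along a vertical line.*

*Proof.* If there is a negative atom, then $\mathcal B$ and $\mathcal B^*$ satisfy the analogue of (5.3), and we apply (5.2).

Otherwise $g$ is analytic in the right half plane, with
$$g'(\eta)=\int\frac{\eta^2\,d\nu_\infty(x)}{1+x\eta},\qquad g'''(\eta)=\int\frac{2\,d\nu_\infty(x)}{(1+x\eta)^3},\qquad g''(0)=0 .$$
Thus $g'''$ is positive and nonincreasing on $(0,\infty)$. For $\eta=t+iy$ with $t>0$,
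$$|g'''(\eta)|\le g'''(t)\le g''(t)/t.\tag{5.5}$$
Moreover,
$$\frac{\operatorname{Im}g'(\eta)}y=\int\frac{2t+x|\eta|^2}{1+x(2t+x|\eta|^2)}\,d\nu_\infty(x)$$
is nondecreasing in $|y|$, and equals $g''(t)$ at $y=0$. Hence
$$\partial_y\operatorname{Re}g(t+iy)\le-g''(t)\,y,\qquad y\ge0.\tag{5.6}$$

Together with the exponential decay of $e^g$ on the rays, (5.6) allows us to deform $\Gamma_0$ into any line $\operatorname{Re}\eta=t>0$. It follows that $\mathcal B(s)=O(e^{-ts})$ on $\mathbb R$ for every $t>0$. Fourier inversion gives (5.4).

For large $s$ choose $t$ with $g'(t)=s$. Then $t\to\infty$ and $t\le Cs$. By (5.5), (5.6) and dominated convergence,
$$\mathcal B(s)\sim\frac{e^{g(t)-st}}{\sqrt{2\pi g''(t)}},\qquad\mathcal B^*(s)\le Cs^2\mathcal B(s).$$
Since $\mathcal B$ decays faster than any exponential, the error in (5.2) is $o(\mathcal A\mathcal B)$. ∎

By the lemma, $D_\infty$ is not constant. Being continuous, it takes two different values in $(0,1)$. By (5.1), $\beta$ and $\gamma$ then converge to finite limits, with $\beta>0$, and
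$$D_\infty(s)=F(\beta s+\gamma),\qquad s\ge0 .$$
From (4.1) and the lemma we get
$$\mathcal A(s)\mathcal B(s)\sim Cs^{-1/2}e^{-\frac43(\beta s+\gamma)^{3/2}}.$$
If there is a negative atom, the left hand side decays only exponentially, which is a contradiction.

If there is none, (5.3) gives
$$\mathcal B(s)\sim Cs^{1/2-\kappa}e^{s/x_+-\frac43(\beta s+\gamma)^{3/2}}.$$
Apply Laplace's method to (5.4). The maximum is at $s\sim t^2/(4\beta^3)$ and has width of order $\sqrt t$. We obtain
$$g(t)=P(t)-(2\kappa-\tfrac32)\log t+o(1),\qquad t\to\infty,$$
where $P$ is a cubic polynomial.

The nonincreasing function $g'''$ must then converge to the constant $P'''$. Hence $\phi=g-P$ satisfies $\phi'''\ge0$, and
$$\phi(4t)-3\phi(3t)+3\phi(2t)-\phi(t)\ge0 .$$
But the left hand side tends to $-(2\kappa-\frac32)\log\frac{32}{27}<0$. This contradiction completes the proof of theorem 1.1.
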